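\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathfrak E}
\newcommand{\MM}{\mathfrak M}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bM}{\mathbf M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sN}{\mathsf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\setminus}
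\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The critical window and the plateau of the $\varphi^4$ and Ising models\\ above the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the finite-size scaling of the one-component $\varphi^4$ model at any coupling, and of the Ising model, on a torus of volume $V$ in every dimension above the upper critical one. The interaction is the Laplacian or any of its fractional powers. Throughout the window of width $V^{-1/2}$ around the infinite-volume critical point, the rescaled field converges to a random constant with density proportional to $\exp(-\sa sy^2/2-\sfb y^4/4)$. The second moment of this law gives the exact height of the plateau of the two-point function.

Above the upper critical dimension, this proves a conjecture of Liu, Panis and Slade and the one-component case of a conjecture of Park. The proofs use random currents and the Lee--Yang theorem, and need no small parameter.
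\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The subject of this paper is the finite-size scaling of critical ferromagnets with periodic boundary conditions. Br\'ezin and Zinn-Justin \cite{BZ} predicted that in high dimensions only the zero Fourier mode feels the interaction. The average spin should then have the same quartic limit law as in the Curie--Weiss model \cite{SG,EN}.

For weak coupling, this picture has been established by renormalisation group methods. It was proved for the hierarchical $|\varphi|^4$ model in \cite{MPS,PS}. Park \cite{P} proved it on the Euclidean torus, exactly at the critical point, for $d\ge4$ and the interactions $(-\Delta)^{1-\eta/2}$ with $\eta<1/2$, and conjectured the extension to the critical window. Much less is known without a small parameter. For the nearest-neighbour Ising model in $d>4$, Liu, Panis and Slade \cite{LPS} found the orders of magnitude at the high-temperature edge of the window, and conjectured the limit law and the height of the plateau.

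We prove these predictions for one-component spins above the upper critical dimension. The results hold in the whole window, for every coupling and for every $\eta\in[0,2)$.

\subsection{Definition of the model}

Let $\eta\in[0,2)$ and $\alpha=2-\eta$. We always assume
\[
d>d_{c,u}=2\alpha .
\]
The case $\eta=0$ is the nearest-neighbour model in $d\ge5$. Let $\mathbb T_L=(\Z/L\Z)^d$ and $V=L^d$. We take $L$ even, only in order to quote the infrared bound.

\begin{definition}
For $g>0$ and $\nu\in\R$, the $\varphi^4$ model is the probability measure on $\R^{\mathbb T_L}$ with density proportional to
\[
\exp\Big(-\tfrac12(\varphi,(-\Delta)^{\alpha/2}\varphi)-\sum_x\big(\tfrac12\nu\varphi_x^2+\tfrac14g\varphi_x^4\big)\Big).
\]
The Ising model is the measure on $\{\pm1\}^{\mathbb T_L}$ with weights $\exp(-\frac\beta2(\varphi,(-\Delta)^{\alpha/2}\varphi))$. A field $h\ge0$ multiplies either weight by $e^{hM}$, where $M=\sum_x\varphi_x$.
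\end{definition}

Let $\nu_c$ and $\beta_c$ be the points at which the susceptibility on $\Z^d$ diverges. We put $\tau=\nu-\nu_c$ in the first model and $\tau=\beta_c-\beta$ in the second. At zero field we write $\av{\cdot}_{L,\tau}$ for the expectation, $G_{L,\tau}(x)=\av{\varphi_0\varphi_x}_{L,\tau}$ and $\chi_L(\tau)=\sum_xG_{L,\tau}(x)$. The magnetisation per site is $m_L(\tau,h)$. The index $L=\infty$ refers to $\Z^d$, and $G_c=\lim_{\tau\downarrow0}G_{\infty,\tau}$. Points of $\mathbb T_L$ are represented by $x\in\Z^d$ with $|x|_\infty\le L/2$.

\subsection{The limiting law}

Given $\sa,\sfb>0$ and $s\in\R$, let $Y_s$ be a real random variable with density proportional to
\begin{equation}\label{eq:Y}
\exp\big(-\tfrac12\sa sy^2-\tfrac14\sfb y^4\big).
\end{equation}
The constants $\sa,\sfb$ below depend on the model, that is, on $d$, $\eta$ and $g$. They are the same in all statements.

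\subsection{Two-point function and plateau}

\begin{theorem}\label{thm:plateau}
Let $\eta\in[0,2)$ and $d>4-2\eta$. For the $\varphi^4$ model with any $g>0$, and for the Ising model, there exist $\sa,\sfb\in(0,\infty)$ with the following property. For every $s\in\R$ and $\tau=sV^{-1/2}$, we have $\max_x|G_{L,\tau}(x)-G_c(x)|=O(V^{-1/2})$ and
\begin{equation}\label{eq:plateau}
G_{L,\tau}(x)=G_c(x)+\big(\E[Y_s^2]+o(1)\big)V^{-1/2},
\end{equation}
where $o(1)$ tends to $0$ as $|x|\to\infty$, uniformly in $L$.
\end{theorem}

For the nearest-neighbour Ising model, \eqref{eq:plateau} is the plateau conjectured in \cite[Section 1.3]{LPS}. Some condition on $x$ is needed, since $G_{L,\tau}(0)=G_c(0)$ for Ising spins. The two-sided bounds of \cite{LPS} hold up to constants and require $s$ to be large. The plateau theorem of \cite{P} concerns $s=0$ and small $g$, and allows an additional error $o(G_c(x))$.

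\subsection{Torus scaling limit in the critical window}

\begin{theorem}\label{thm:limit}
In the setting of Theorem~\ref{thm:plateau}, for every $s\in\R$ and every continuous $f:(\R/\Z)^d\to\R$,
\[
\lim_{L\to\infty}\Big\langle\exp\Big(V^{-3/4}\sum_xf(x/L)\varphi_x\Big)\Big\rangle_{L,\,sV^{-1/2}}=\E\Big[\exp\Big(Y_s\int f\Big)\Big].
\]
Moreover, $\chi_\infty(\tau)\sim1/(\sa\tau)$ as $\tau\downarrow0$.
\end{theorem}

\begin{corollary}
For every $s\in\R$, $\chi_L(sV^{-1/2})\sim\E[Y_s^2]\,V^{1/2}$. At the critical point,
\[
\lim_{L\to\infty}\frac{\av{M^4}_{L,0}}{\av{M^2}_{L,0}^2}=\frac{\Gamma(1/4)^4}{8\pi^2}=2.188\ldots
\]
\end{corollary}
\begin{proof}
Take $f$ constant. Convergence of moment generating functions implies convergence of moments.
\end{proof}

\begin{remark}
For one component, $d>d_{c,u}$ and even side lengths, Theorem~\ref{thm:limit} contains the non-Gaussian limit of \cite[Section 1.5]{P} and proves the critical window conjecture of \cite[Section 1.6]{P}. It also removes the restrictions $g\ll1$, $\eta<1/2$ and $d\ge4$, and the side length need not be a power of a large integer. For the nearest-neighbour Ising model it is the limit law conjectured in \cite{LPS}. In that case the asymptotic formula for $\chi_\infty$ is due to Panis \cite{Pan}.
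\end{remark}

\subsection{Open problems}

The theorems do not extend as stated to $d=d_{c,u}$, where logarithmic corrections appear \cite{P}. We do not treat that dimension, spins with several components, or free boundary conditions. Nor do we obtain the asymptotics of $G_c$ or the Gaussian limit of the non-zero Fourier modes. In these respects the weak-coupling results of \cite{P} are not superseded.

\subsection{Outline of the method}

The main step is to show that a change of $s$ tilts the law of $Y=V^{-3/4}M$ by a Gaussian factor. Equivalently, the moment generating function of $Y$ asymptotically solves a heat equation.

Section~\ref{sec:mv} proves a mean value property: a source of a random current can be replaced by an average of sources spread over the torus. The averaging kernel does not depend on the distant environment. The idea of inserting a source by switching comes from the mixing theorem of Aizenman and Duminil-Copin \cite{AD}. Here the auxiliary current is subcritical, so that its temperature measures length along the cluster, also beyond the diameter of the torus. We iterate the insertion in a signed version of Nummelin's splitting \cite{Num}. Section~\ref{sec:energy} applies the mean value property to both spins of an edge, and this gives the heat equation.

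By the heat equation, every Gaussian tilt of a limit law has the Lee--Yang property. Newman \cite{N76} classified such laws. In Section~\ref{sec:limit} we compare tori of different volumes to exclude all of them except \eqref{eq:Y}. The plateau is treated in Section~\ref{sec:plateau}. The comparison of the torus with $\Z^d$ is deferred to Section~\ref{sec:cover}.

\subsection{Notation and classical results}

We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. An even function on a group is identified with the matrix $f(x,y)=f(y-x)$, and $\delta$ is the identity.

We use the Griffiths, FKG, GHS, Lebowitz and Simon--Lieb inequalities freely; see \cite{FFS}. In particular, let $G$ be the zero-field two-point function of a ferromagnet. If the couplings are lowered by a symmetric matrix $\dd\ge0$, the new two-point function $G'$ satisfies
\begin{equation}\label{eq:leb}
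0\le G-G'\le G\dd G .
\end{equation}
The same holds for an increase of $\nu$. In a field,
\begin{equation}\label{eq:ghs}
\av{\varphi_x}_h\le h\sum_yG(x,y),\qquad 0\le\av{\varphi_x\varphi_y}_h-G(x,y)\le\av{\varphi_x}_h\av{\varphi_y}_h .
\end{equation}

For $\alpha<2$ the couplings are a positive mixture of the resolvents $(u-\Delta)^{-1}$, $u>0$, and are $O(|x|^{-d-\alpha})$. Hence both models are ferromagnetic and reflection positive, and the following classical results apply.

\begin{itemize}
\item[(C1)] \emph{Infrared bound} \cite{FILS}. For $|\tau|$ small and $h\ge0$, the Fourier transform of $\av{\varphi_0\varphi_x}$ on $\mathbb T_L$ is $O(|p|^{-\alpha})$ at $p\ne0$. Consequently $G_c\in\ell^2(\Z^d)$, $\sum_{|x|_\infty\le L}G_c(x)\lesssim L^\alpha$ and $\|G_{L,\tau}\|_2^2\lesssim1+\chi_L^2/V$.
\item[(C2)] \emph{Reflection monotonicity} \cite{MMS,Heg}. $G_{\infty,\tau}(y)\le G_{\infty,\tau}(x)$ if $|y|_\infty\ge|x|_1$.
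\item[(C3)] \emph{High-temperature phase} \cite{FFS}. For $\tau>0$, the two-point function, susceptibility and magnetisation of a rectangular torus converge to those of $\Z^d$ as its sides grow. Also $\chi_\infty(\tau)\to\infty$ as $\tau\downarrow0$.
\item[(C4)] \emph{Tree bound} \cite{A82}. The fourth cumulant of $M$ is $O(V\chi_L^4)$.
\item[(C5)] \emph{Lee--Yang theorem} \cite{SG,N75}. $\av{e^{tM}}_{L,\tau}=\prod_j(1+t^2/t_j^2)$ for some $t_j>0$.
\item[(C6)] \emph{Newman's classification} \cite{N76}. Let $\mu$ be an even probability measure such that the Fourier transform of $e^{-uy^2}\mu(dy)$ has only real zeros for every $u>0$. Then either $\mu=\frac12(\delta_{y_0}+\delta_{-y_0})$, or $\mu$ has density proportional to $y^{2k}e^{-U(y)}$, where $k\in\Z_{\ge0}$ and
\begin{equation}\label{eq:newman}
U(y)=u_2y^2+u_4y^4+\sum_j\Big(\frac{y^2}{a_j^2}-\log\Big(1+\frac{y^2}{a_j^2}\Big)\Big),
\end{equation}
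with $u_2\in\R$, $u_4\ge0$, $a_j>0$ and $\sum_ja_j^{-4}<\infty$.
\end{itemize}

\section{Random currents and backbones}\label{sec:currents}

Sections~\ref{sec:currents}--\ref{sec:energy} concern an Ising model, with spins $\sigma_x$, on a finite abelian group $T$ of order $V$. This generality includes the block-spin approximations of $\varphi^4$, as we check in Section~\ref{sec:limit}.

\subsection{Setting}

Let $J,J'\ge0$ be even functions on $T$ that vanish at $0$ and satisfy
\begin{equation}\label{eq:JJ}
\|J\|_1\le R,\qquad\|J'\|_1=1,\qquad J'\le RJ .
\end{equation}
Let $\av\cdot_{\eps,h}$ have couplings $J-\eps J'$ and field $h$. Let $G_\eps$ be its two-point function at $h=0$, and put $G=G_0$ and $\chi=\|G\|_1$.

\begin{assumption}\label{ass}
There are $\lambda\ge R$ and an even function $\Gamma\ge0$, with $\|\Gamma\|_1\le\lambda$ and $\|\Gamma\|_2\le R$, such that the following hold for $0\le\eps\le1/\lambda$ and $0\le h\le RV^{-3/4}$.
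\begin{itemize}
\item[(i)] $G_\eps\le\Gamma+R/(\eps V+V^{1/2})$, and $\chi\ge V^{1/2}/R$.
\item[(ii)] The Fourier transform of $\av{\sigma_0\sigma_x}_{\eps,h}$ is at most $\lambda$ away from the zero mode.
\end{itemize}
\end{assumption}

In this setting all constants depend only on $R$. We put
\[
\Lambda=V^{1/2}/\lambda,\qquad r=\exp\sqrt{\log\Lambda},\qquad\theta=r^{-c_1},
\]
where $c_1>0$ is chosen in Section~\ref{sec:mv}, and we assume that $\Lambda$ is large. Any term $r^C\Lambda^{-c}$ is then $O(\theta)$. For $\lambda\le\ell\le V^{1/2}$ let
\[
G_{[\ell]}=G_{1/\ell},\qquad p_\ell=\ell^{-1}G_{[\ell]}*J',\qquad b=(\delta+J)*G^2,
\]
where $G^2$ is the pointwise square. By (i),
\begin{equation}\label{eq:basic}
G_{[\ell]}\le\Gamma+R\ell/V,\quad\|G_{[\ell]}\|_1\lesssim\ell,\quad\chi\asymp V^{1/2},\quad\|p_\ell\|_1+\|b\|_1+\|G*G\|_\infty\lesssim1 .
\end{equation}

\subsection{Currents}

Let $\EE$ be a disjoint union of intervals $I_{xy}$ of length $J_{xy}$, one for each unordered pair. We regard a point of $I_{xy}$ as an edge between $x$ and $y$. Label the points by $[0,1/\lambda]\cup\{\infty\}$, so that the points of $I_{xy}$ with label at most $\eps$ have measure $\eps J'_{xy}$. A point is \emph{$\ell$-marked} if its label is at most $1/\ell$.

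An \emph{environment} is a measurable set $\omega\subset\EE$. It defines couplings $|\omega\cap I_{xy}|$ and a two-point function $G_\omega\le G$. We obtain $\omega[\ell]$ by removing the $\ell$-marked points, so $\EE[1/\eps]$ has couplings $J-\eps J'$. For a set of vertices $S$, we obtain $\omega\sm S$ by removing all points incident to $S$. The \emph{deficiency} of $\omega$ in $\omega'\supset\omega$ is $\dd_{xy}=|(\omega'\sm\omega)\cap I_{xy}|$, and we put $\dd(x)=\sum_y\dd_{xy}$. Unless stated otherwise, $\omega'=\EE$.

A \emph{current} is a finite set $n\subset\omega$. Its sources $\partial n$ are the vertices of odd degree. Currents carry the measure $dn=\sum_k\mathrm{Leb}^k/k!$. Let $Z_\omega$ be the mass of $\{\partial n=\emptyset\}$, and let
\[
\bM^A_\omega(dn)=Z_\omega^{-1}\one_{\partial n=A}\,dn .
\]
This measure has total mass $\av{\sigma_A}_\omega$. We write $xy$ for $\{x\}\triangle\{y\}$. Three standard facts will be used \cite{A82,FFS}.

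\emph{Switching.} Let $\omega'\subset\omega_1\cap\omega_2$. On the event that $x\lr y$ in $(n_1\cup n_2)\cap\omega'$, the union $n_1\cup n_2$ has the same distribution under $\bM^{A_1}_{\omega_1}\otimes\bM^{A_2}_{\omega_2}$ and under $\bM^{A_1\triangle xy}_{\omega_1}\otimes\bM^{A_2\triangle xy}_{\omega_2}$.

\emph{Deleting a point.} A sum over the points of $n$ in a set $E\subset I_{xy}$ may be replaced by the factor $|E|$, if we delete the point and change the sources by $xy$.

\emph{Monotonicity.} By the Griffiths inequality, for each $E\subset\EE$,
\begin{equation}\label{eq:mono}
Z_{\omega\sm E}/Z_\omega\ \text{ is decreasing in }\omega .
\end{equation}
Given a union of clusters with vertex set $A$, the rest of a current is a current in $\omega\sm A$. By \eqref{eq:mono}, the density of a sourceless cluster can only increase when points that it does not use are removed from $\omega$.

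\subsection{Backbones}

Order the points at each vertex by increasing label, and break ties in a fixed way. The \emph{backbone} of a current with sources $zw$ starts at $z$, always crosses the first unused point of the current at its present vertex, and stops on reaching $w$.

For a path $\gamma$ let $\gamma^+$ be its endpoint, and let $[\gamma]$ be the set of vertices from which it departs. Let $\bar\gamma\subset\EE$ be the scanned set: at each departure, it includes all points up to the one crossed. We only consider paths that never cross a previously scanned point. The backbone begins with $\gamma$ exactly when $n\cap\bar\gamma=\gamma$ and $w\notin[\gamma]$. So $\gamma$ has density
\[
\rho_\omega(\gamma)=\one_{\gamma\subset\omega}\,Z_{\omega\sm\bar\gamma}/Z_\omega ,
\]
and the rest of the current is distributed by $\bM^{\gamma^+w}_{\omega\sm\bar\gamma}$. We have $\rho_\omega(\gamma_1\gamma_2)=\rho_\omega(\gamma_1)\rho_{\omega\sm\bar\gamma_1}(\gamma_2)$. Splitting the backbone at its first visit to a vertex set $S$, and using \eqref{eq:mono}, gives
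\begin{equation}\label{eq:simon}
G_\omega(x,y)-\one_{x,y\notin S}\,G_{\omega\sm S}(x,y)\le\sum_{v\in S}G_\omega(x,v)G_\omega(v,y).
\end{equation}
An \emph{$\ell$-path} is a path whose last point is its only $\ell$-marked point.

\begin{lemma}\label{lem:bb}
Let integrals run over $\ell$-paths from $z$.
\begin{itemize}
\item[(a)] $\int_{\gamma^+=z'}\rho_\omega\le\ell^{-1}(G_{\omega[\ell]}J')(z,z')\le p_\ell(z,z')$. Under the further condition $v\in[\gamma]$, the integral is at most $G_{[\ell]}(z,v)p_\ell(v,z')$.
\item[(b)] $\big|G_\omega(z,w)-\int\rho_\omega(\gamma)G_{\omega\sm\bar\gamma}(\gamma^+,w)\,d\gamma\big|\lesssim G_{[\ell]}(z,w)$.
\item[(c)] Let $\omega$ have deficiency $\dd$ in $\omega'$. For every path $\gamma\subset\omega$,
\begin{equation}\label{eq:ratio}
0\le1-\rho_{\omega'}(\gamma)/\rho_\omega(\gamma)\lesssim\sum_{v\in[\gamma]}(b*\dd)(v).
\end{equation}
Moreover $\int_{\gamma^+=z'}|\rho_{\omega'}-\rho_\omega|\le\sum_{x,y}\dd_{xy}\psi(x,y,z')$, where $\psi\ge0$ does not depend on $\omega,\omega'$ and $\sum_{z'}\psi(x,y,z')\lesssim(G_{[\ell]}*b)(z,x)$.
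\end{itemize}
\end{lemma}
\begin{proof}
(a) Marked points are scanned first. So the last point leaves a vertex $x$ at the first visit to $x$, and the preceding path is a complete backbone from $z$ to $x$ in $\omega[\ell]$. Now apply \eqref{eq:mono}. For the second bound, split at the first visit to $v$.

(b) The backbones that reach $w$ without a mark have mass at most $G_{[\ell]}(z,w)$. The $\ell$-paths with $w\in[\gamma]$ are bounded by (a).

(c) Turning the couplings on linearly, we write $-\log\rho_\omega(\gamma)$ as an integral of $\sum_{\{v,y\}}|\omega\cap\bar\gamma\cap I_{vy}|\av{\sigma_v\sigma_y}$. We do the same for $\omega'$. By \eqref{eq:leb}, the difference is at most
\[
\sum_{v\in[\gamma]}\Big(\dd(v)+\sum_yJ_{vy}(G\dd G)(v,y)\Big).
\]
Since $2(G\dd G)(v,y)\le(G^2*\dd)(v)+(G^2*\dd)(y)$, this proves \eqref{eq:ratio}. With (a), it also handles the $\ell$-paths inside $\omega$.

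Split any other $\ell$-path at its first point outside $\omega$. The first returns from a vertex $x$ to itself have total weight equal to the probability that a sourceless current meets $x$, which is at most $1-e^{-R}$. Thus all unmarked paths from $z$ to $x$ have weight at most $e^RG_{[\ell]}(z,x)$. The contribution is therefore at most $e^R\sum_{x,y}G_{[\ell]}(z,x)\dd_{xy}(\delta+p_\ell)(y,z')$.
\end{proof}

\begin{lemma}\label{lem:cl}
\begin{itemize}
\item[(a)] Let $\omega'\subset\omega$ and $\bQ=\bM^{zw}_\omega\otimes\bM^\emptyset_{\omega'}$. Let $S$ be the cluster of $z$ in $(n\cup n')\cap\omega'$. Then $\bQ[u\in S]=G_{\omega'}(z,u)G_\omega(u,w)$, and
\begin{multline*}
\bQ[u,v\in S]\le\sum_yG_{\omega'}(z,y)G_{\omega'}(y,u)G_{\omega'}(y,v)\\
\times\big(G(y,v)G(u,w)+G(y,u)G(v,w)+G(u,v)G(y,w)\big).
\end{multline*}
\item[(b)] Let $\omega$ have deficiency $\dd$ in $\omega'$. Under $\bM^\emptyset_{\omega'}$, the cluster of $v$ has a point outside $\omega$ with probability at most $(b*\dd)(v)$.
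\item[(c)] Take independent sourceless currents in two environments that contain $\omega'$. The probability that their union contains a path from $v'$ to $v$, with all points but the first in $\omega'$, is $O(b(v',v))$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The first formula follows by switching. Switching also gives $\bQ[u,v\in S]=\bM^{uw}_\omega\otimes\bM^{zu}_{\omega'}[v\lr u]$, where connections are in $\omega'$. On the complementary event, condition on the cluster $S_v$ of $v$. This shows that
\[
\bQ[u,v\in S]=\bM^{uw}_\omega\otimes\bM^\emptyset_{\omega'}\big[G_{\omega'}(z,u)-\one_{z,u\notin S_v}G_{\omega'\sm S_v}(z,u)\big].
\]
Apply \eqref{eq:simon}. By switching, the event $y\in S_v$ has mass $G_{\omega'}(y,v)\av{\sigma_u\sigma_w\sigma_y\sigma_v}_\omega$. The Lebowitz inequality completes the proof.

(b) Delete a point of $I_{xy}\sm\omega$ such that $v\lr x$ without it. By (a), the probability is at most $(G\dd G)(v,v)\le(b*\dd)(v)$.

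(c) Delete the first point, which joins $v'$ to some $y$, and switch along the rest. This gives the bound $2\sum_yJ_{v'y}G(v',v)G(y,v)$.
\end{proof}

\section{A mean value property}\label{sec:mv}

In this section we move the source $z$ of $G_{\omega\sm B}(z,w)$. The set $B\subset\EE$ is an arbitrary small obstacle, which may surround $z$. The pair $(\omega,w)$ represents the distant environment.

\begin{definition}
A \emph{sink law} is a measure $\MM$ on pairs $(\omega,w)$ such that $\MM[w=v]\le1$ for each $v\in T$. We write $\|X\|=\int|X|\,d\MM$. The \emph{defect} of $\MM$ is
\[
\xi(x)=V^{-1/2}\sum_y\max_v\int\dd_{xy}\,G(v,w)\,d\MM .
\]
\end{definition}

We estimate $\|\cdot\|$ in two ways. A bound that does not depend on $\omega$ is summed over $w$. A bound $\sum_{x,y,v}\dd_{xy}\psi(x,y,v)G(v,w)$, with $\sum_v\psi(x,y,v)\le q(z,x)$, contributes at most $V^{1/2}(q*\xi)(z)$. If $\MM$ is the product of a probability law for $\omega$ and counting measure for $w$, then $\xi(x)\lesssim\E\,\dd(x)$.

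\begin{proposition}\label{prop:mv}
There is a probability kernel $\pi$ on $T$ with the following property. For each $z\in T$ and $B\subset\EE$ with $|B|\le\lambda\Lambda^{1/3}$, there is $K_{B,z}:T\to\R$ with $\|K_{B,z}\|_1\le3$ and $\|K_{B,z}\|_\infty\le r/V$ such that, for every sink law,
\begin{equation}\label{eq:mv}
\Big\|G_{\omega\sm B}(z,w)-\sum_uK_{B,z}(u)G_\omega(u,w)\Big\|\lesssim V^{1/2}\Big(\theta+\Lambda^{-1/3}V^{1/2}(\pi*\xi)(z)\Big).
\end{equation}
The same bound holds with $G_{\omega\sm B}(u,w)$ in the sum.
\end{proposition}

\subsection{Locality of a subcritical cluster}

Fix $B$ and $z$. Let $r\lambda\le\ell\le V^{1/2}/r^2$ and $\ell'=r\ell$. Write $\varpi=\omega\sm B$ and
\[
\bQ=\bM^{zw}_\varpi\otimes\bM^\emptyset_{\varpi[\ell]} .
\]
Let $S$ be the cluster of $z$ in $(n\cup n')\cap\EE[\ell]$, and put $\sN=|S|/\ell$. We show that, given the backbone up to its first $\ell'$-mark, the law of $\sN$ hardly depends on $(\omega,w)$.

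Let $\gamma$ be an $\ell'$-path from $z$. Its \emph{tail} is the set of vertices visited after its last but one $\ell$-marked point. If $\gamma$ has only one $\ell$-marked point, the tail consists of all its vertices. For currents $n_0,n'$, let $\hat S$ be the set of vertices joined to $z$ in $(\gamma\cup n_0\cup n')\cap\EE[\ell]$ by a path that avoids the tail. Let
\[
\bP^\varpi_\gamma=\bM^\emptyset_{\varpi[\ell']\sm\bar\gamma}\otimes\bM^\emptyset_{\varpi[\ell]},\qquad\bP_\gamma=\bP_\gamma^{\EE\sm B}
\]
be laws for $(n_0,n')$, with expectations $\bE^\varpi_\gamma$ and $\bE_\gamma$. For every $\varpi$,
\begin{align}
\bP^\varpi_\gamma[v\in\hat S]&\lesssim\sum_{v'\in[\gamma]\sm\text{tail}}b(v',v),\label{eq:S1}\\
\int_{\gamma^+=z'}\rho_\varpi(\gamma)\,\bE^\varpi_\gamma|\hat S|\,d\gamma&\le(G_{[\ell]}*p_{\ell'})(z,z').\label{eq:S2}
\end{align}
For \eqref{eq:S1}, apply Lemma~\ref{lem:cl}(c), with $\omega'=\varpi[\ell]\sm\bar\gamma$, to the part of a connecting path after its last visit to $[\gamma]$. For \eqref{eq:S2}, remove the last point of $\gamma$. This leaves a backbone $\gamma_1$ from $z$ to some $x$, with $\rho_\varpi(\gamma)\le\rho_{\varpi[\ell']}(\gamma_1)$ and $\varpi[\ell']\sm\bar\gamma=\varpi[\ell']\sm\bar\gamma_1$. With the larger weight, $\gamma_1\cup n_0$ is distributed by $\bM^{zx}_{\varpi[\ell']}$, so Lemma~\ref{lem:cl}(a) applies.

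\begin{lemma}\label{lem:loc}
Let $q=G_{[\ell']}*b*b$. For every function $f$ with $|f|\le1$,
\[
\Big\|\bQ[f(\sN)]-\int\rho_{\EE\sm B}(\gamma)\,\bE_\gamma\big[f(|\hat S|/\ell)\big]\,G_{\varpi\sm\bar\gamma}(\gamma^+,w)\,d\gamma\Big\|\lesssim V^{1/2}\big(r^{-1}+(q*\xi)(z)\big).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: replacing $S$ by $\hat S$.} By deleting a point and switching, the event that an $\ell'$-marked point of $n$ has an endpoint in $S$ has mass at most $(G_{[\ell]}*J'*G)(z,w)/\ell'$. Outside this event $S$ misses the tail, so $S=\hat S$. Put $\bQ_\gamma=\bM^{\gamma^+w}_{\varpi\sm\bar\gamma}\otimes\bM^\emptyset_{\varpi[\ell]}$. As in Lemma~\ref{lem:bb}(b), we can replace $\bQ[f(\sN)]$ by $\int\rho_\varpi(\gamma)\bQ_\gamma[f(|\hat S|/\ell)]\,d\gamma$. The error has norm $O(\ell'+\chi/r)$.

\emph{Step 2: replacing $\bQ_\gamma$ by $G_{\varpi\sm\bar\gamma}(\gamma^+,w)\bP^\varpi_\gamma$.} We determine $\hat S$ by queries. While some unqueried vertex $v$ is known to lie in $\hat S$, reveal its whole cluster in $n_0$ and its whole cluster in $n'$. The query \emph{fails} if the first cluster contains $\gamma^+$ (equivalently $w$) or an $\ell'$-marked point.

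Consider a sequence of answers without failure, and let $A$ be the vertex set of the revealed clusters of $n_0$. By \eqref{eq:mono}, its density under $\bQ_\gamma$ is at most $G_{\varpi\sm\bar\gamma\sm A}(\gamma^+,w)$ times its density under $\bP^\varpi_\gamma$. The two measures that we are comparing have equal total mass. Hence the total variation distance between the two distributions of $\hat S$ is at most twice the $\bQ_\gamma$-mass of failure.

After such a sequence, the rest of $n_0$ is distributed by $\bM^{\gamma^+w}_{\varpi\sm\bar\gamma\sm A}$. By Lemma~\ref{lem:cl}(a), the cluster of $v$ contains $\gamma^+$ with mass at most $G(\gamma^+,v)G(v,w)$. By Lemma~\ref{lem:cl}(b), it avoids $\gamma^+$ and has an $\ell'$-mark with mass $O(G(\gamma^+,w)/\ell')$. So the mass of failure is at most a constant times
\[
\sum_v\bP^\varpi_\gamma[v\in\hat S]\Big(G(\gamma^+,v)G(v,w)+G(\gamma^+,w)/\ell'\Big).
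\]
Integrate against $\rho_\varpi$. By \eqref{eq:S2}, the second term has norm $O(\chi/r)$. For the first term use \eqref{eq:S1}. After the first visit to a vertex $v'$ outside the tail, $\gamma$ consists of an $\ell$-path followed by an $\ell'$-path. So the pair $(v',\gamma^+)=(v',z')$ has weight at most $G_{[\ell']}(z,v')(p_\ell*p_{\ell'})(v',z')$. By \eqref{eq:basic}, the norm of the first term is at most a constant times
\[
\chi\,\ell'\,\|p_\ell*p_{\ell'}*G\|_\infty\lesssim\chi\big(\lambda/\ell+\ell'\chi/V\big)\lesssim\chi/r .
\]

\emph{Step 3: removing the dependence on $\omega$.} Replace $\rho_\varpi$ by $\rho_{\EE\sm B}$, using Lemma~\ref{lem:bb}(c). To replace $\bP^\varpi_\gamma$ by $\bP_\gamma$, run the same queries under $\bP_\gamma$. This time a query fails if it reveals a point outside $\omega$. By \eqref{eq:mono}, sequences without failure have a larger density under $\bP^\varpi_\gamma$. By Lemma~\ref{lem:cl}(b) and \eqref{eq:S1}, the total variation distance is $O(\sum_{v'\in[\gamma]}(b*b*\dd)(v'))$. By Lemma~\ref{lem:bb}(a), both replacements cost $O(V^{1/2}(q*\xi)(z))$.
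\end{proof}

\subsection{One step of the splitting}

For a small constant $\delta_0>0$, let $f_0(x)=1-\delta_0\min(x,\sqrt r)$. Define a signed measure on $\ell'$-paths and a kernel by
\[
\nu(d\gamma)=\rho_{\EE\sm B}(\gamma)\,\bE_\gamma\big[f_0(|\hat S|/\ell)\big]\,d\gamma,\qquad k(u)=\delta_0\ell^{-1}G_{(\EE\sm B)[\ell]}(z,u).
\]
Neither depends on the sink law. Put $\chi(B,z)=\sum_wG_{\EE\sm B}(z,w)$ and $e=r^{-1/2}+|B|/\ell$.

\begin{lemma}\label{lem:step}
If $\delta_0$ is small enough, then
\begin{gather}
\Big\|G_\varpi(z,w)-\sum_uk(u)G_\omega(u,w)-\int G_{\varpi\sm\bar\gamma}(\gamma^+,w)\,\nu(d\gamma)\Big\|\lesssim V^{1/2}\big(e+\sqrt r\,(q*\xi)(z)\big),\label{eq:st1}\\
\int\chi(B\cup\bar\gamma,\gamma^+)\,|\nu|(d\gamma)+\tfrac12\chi\|k\|_1\le\chi(B,z)+O(eV^{1/2}),\label{eq:st2}\\
\delta_0\,\chi(B,z)\le\chi\|k\|_1+O(eV^{1/2}).\label{eq:st3}
\end{gather}
The distribution of $\gamma^+-z$ under $|\nu|$ is bounded by $p_{\ell'}+\ell^{-1}G_{[\ell]}*p_{\ell'}$, which has mass $O(1)$. Also $\int|\bar\gamma|\,|\nu|(d\gamma)\lesssim\sqrt r\,\ell'$.
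\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cl}(a), $\bQ[\sN]=\ell^{-1}\sum_uG_{\varpi[\ell]}(z,u)G_\varpi(u,w)$. Applying \eqref{eq:leb} to both factors gives
\begin{equation}\label{eq:first}
\Big\|\delta_0\bQ[\sN]-\sum_uk(u)G_\omega(u,w)\Big\|\lesssim V^{1/2}\big(|B|/\ell+(q*\xi)(z)\big).
\end{equation}
Now sum the second bound of Lemma~\ref{lem:cl}(a) over $w,u,v$. For fixed $y$, each of the three terms gives $O(\chi\ell)\,G_{(\EE\sm B)[\ell]}(z,y)$, by \eqref{eq:basic}. Hence
\begin{equation}\label{eq:second}
\|\bQ[\sN^2]\|\le C_0\,\chi\|k\|_1/\delta_0\lesssim V^{1/2},
\end{equation}
where $C_0$ does not depend on $\delta_0$.

Since $f_0(x)=1-\delta_0x+O(x^2/\sqrt r)$, Lemma~\ref{lem:loc} applied to $f_0/\sqrt r$ gives \eqref{eq:st1}. Next,
\[
|f_0(x)|\le1-\delta_0x+\big(\tfrac12\delta_0^2+r^{-1/2}\big)x^2 .
\]
Apply Lemma~\ref{lem:loc} to $|f_0|/\sqrt r$, with $\omega=\EE$ and counting measure for $w$. Together with \eqref{eq:first} and \eqref{eq:second}, this gives \eqref{eq:st2} when $C_0\delta_0\le1$. Summing Lemma~\ref{lem:bb}(b) over $w$ and using part (a) of that lemma gives \eqref{eq:st3}. The last two claims follow from \eqref{eq:S2} and Lemma~\ref{lem:bb}(a).
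\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition~\ref{prop:mv}]
Let $j_*=\lfloor c_0\log r\rfloor$ and $\ell_j=\lambda\Lambda^{1/2}r^{2j}$ for $1\le j\le j_*$. We take $c_0\le1/20$, so that $\ell_{j_*}\le\lambda\Lambda^{3/5}$. Apply \eqref{eq:st1} with $\ell=\ell_1$. Apply it again with $\ell=\ell_2$ to the new state $(B\cup\bar\gamma,\gamma^+)$, and continue up to $\ell_{j_*}$. Let $\nu_j$ be the resulting signed measure on the first $j$ paths, and let $k_j$ be the kernel of step $j$. Set
\[
K=\sum_{j=1}^{j_*}\int k_j\,d\nu_{j-1}.
\]
By the last part of Lemma~\ref{lem:step}, $|\nu_j|$ has mass at most $C^j$, and the integral of $e$ at step $j$ is at most $C^jr^{-1/2}$. Choose $c_0$ so that $C^{j_*}\le r^{1/4}$. Then the terms $eV^{1/2}$ add up to $O(r^{-1/4}V^{1/2})$. The defect terms add up to $V^{1/2}$ times the convolution of $\xi$ with a fixed kernel, whose mass is at most $r^2\ell_{j_*}\le\Lambda^{-1/3}V^{1/2}$. We normalise this kernel to define $\pi$.

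Let $x_j$ be the $|\nu_j|$-integral of $\chi(\cdot,\cdot)$ at the state reached after $j$ steps, and let $y_j=\chi\int\|k_j\|_1\,d|\nu_{j-1}|$. By \eqref{eq:st2} and \eqref{eq:st3},
\[
x_j+\tfrac12y_j\le x_{j-1},\qquad\delta_0x_{j-1}\le y_j,
\]
up to errors whose sum over $j$ is $O(r^{-1/4}\chi)$. Therefore $\|K\|_1\le\sum_jy_j/\chi\le3$. The remainder after the last step has norm at most
\[
x_{j_*}\le(1-\delta_0/2)^{j_*}\chi+O(r^{-1/4}\chi)\lesssim\theta V^{1/2},
\]
for a suitable $c_1\in(0,1/4]$. This proves \eqref{eq:mv} for $K$.

By \eqref{eq:basic}, $|K|$ is at most $r/V$ plus a function of mass at most $r\lambda/\ell_1$. So we may truncate $K$ to $[-r/V,r/V]$ without affecting \eqref{eq:mv}. This defines $K_{B,z}$. Finally, by \eqref{eq:leb}, replacing $G_\omega$ by $G_{\omega\sm B}$ in the sum costs $O(r\chi^2|B|/V)=O(\theta V^{1/2})$.
\end{proof}

The defect may be concentrated near the source. In that case we first follow the backbone for a while. Let $\ell_0=\lambda\Lambda^{1/4}$. For an $\ell_0$-path $\gamma$, put $K_\gamma=K_{\bar\gamma,\gamma^+}$ if $|\bar\gamma|\le\lambda\Lambda^{1/3}$, and $K_\gamma=0$ otherwise.

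\begin{corollary}\label{cor:mv}
Let $\omega_1$ be an environment, and let $\MM$ be a sink law under which $\omega\subset\omega_1$. Let $\xi_1$ be the defect computed from the deficiency in $\omega_1$. Then, integrating over $\ell_0$-paths from $x$,
\begin{multline*}
\Big\|G_\omega(x,w)-\int\rho_{\omega_1}(\gamma)\sum_uK_\gamma(u)G_\omega(u,w)\,d\gamma\Big\|\\
\lesssim V^{1/2}\Big(\theta+(G_{[\ell_0]}*b*\xi_1)(x)+\Lambda^{-1/3}V^{-1/2}\|\xi\|_1\Big).
\end{multline*}
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:bb}(b), and replace $\rho_\omega$ by $\rho_{\omega_1}$ using part (c). Then apply Proposition~\ref{prop:mv} for each $\gamma$. The error for a given $\gamma$ is also trivially $O(V^{1/2})$. We use the trivial bound on the paths with $|\bar\gamma|>\lambda\Lambda^{1/3}$, which have mass $O(\Lambda^{-1/12})$. The distribution of $\gamma^+$ is bounded by $O(1/V)$ plus a function of mass $\Lambda^{-1/4}$. We average \eqref{eq:mv} over the first part, and use the trivial bound on the second.
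\end{proof}

\section{The energy in a weak field}\label{sec:energy}

Let $\eps_*=\Lambda^{1/10}V^{-1/2}$, $0\le\eps\le\eps_*$ and $0\le h\le RV^{-3/4}$. Define
\[
D(x,y)=\av{\sigma_x\sigma_y}_{\eps,h}-\av{\sigma_x\sigma_y}_{\eps,0},\qquad\bar D=V^{-2}\sum_{u,v}D(u,v).
\]
By \eqref{eq:ghs}, all magnetisations are $O(V^{-1/4})$ and $0\le D\lesssim V^{-1/2}$. The next result says that a pair of spins responds to the field as a multiple of $(M/V)^2$.

\begin{proposition}\label{prop:energy}
There are numbers $c_{xy}=O(1)$, independent of $\eps$ and $h$, such that
\[
D(x,y)=c_{xy}\bar D+O(\theta V^{-1/2}).
\]
\end{proposition}

\subsection{The mean value property in a field}

We represent the field by intervals of length $h$ that join each vertex to a ghost vertex. For a vertex set $S$, let $G_S$, $\rho_S$ and $H_S$ be the two-point function, the backbone weight and the magnetisation in $\EE[1/\eps]\sm S$. The first two are taken at zero field. We set $H_S=0$ on $S$, which changes it by $O(h)$.

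Let $\mathcal G$ be the cluster of the ghost in two independent sourceless currents. Switching and conditioning on $\mathcal G$ gives the standard identities (cf.\ \cite{AF})
\[
\av{\sigma_x;\sigma_w}=\E\big[\one_{x\notin\mathcal G}\,G_{S\cup\mathcal G}(x,w)\big],\qquad\mathbb P[v\in\mathcal G]=\av{\sigma_v}^2\lesssim V^{-1/2}.
\]
Sum over $w$ and integrate over the field from $0$ to $h$. We obtain
\[
H_S(x)=h\int G_\omega(x,w)\,d\MM+O(h),
\]
where $\MM$ is a product sink law that does not depend on $x$. Its defect in $\EE[1/\eps]\sm S$ is $O(V^{-1/2})$. So for every vertex set $\cC$, Corollary~\ref{cor:mv} gives
\begin{equation}\label{eq:H1}
H_\cC(x)=\int\rho_\cC(\gamma)\sum_uK_\gamma(u)H_\cC(u)\,d\gamma+O(V^{-1/4})\big(\theta+\Lambda^{-1/3}V^{-1/2}|\cC|\big).
\end{equation}
For a vertex set $A$ with $R|A|\le\lambda\Lambda^{1/3}$, let $K_{A,y}$ be the kernel for the obstacle formed by the points incident to $A$. For larger $A$ put $K_{A,y}=0$. In the first case, Proposition~\ref{prop:mv} gives
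\begin{equation}\label{eq:H2}
H_{A\cup\cC}(y)=\sum_vK_{A,y}(v)H_{A\cup\cC}(v)+O(V^{-1/4})\Big(\theta+\Lambda^{-1/3}V^{1/2}\big(\pi*(\delta+J)*\one_\cC\big)(y)\Big).
\end{equation}

\subsection{Cluster representation}

Take two currents in $\EE[1/\eps]$, the first with the ghost and the second without it. From now on, clusters are those of the union and do not pass through the ghost. Let $\Psi(S)$ be the product of the two sourceless partition functions with the vertices of $S$ removed. Let $I^y(\cC)$ be the unnormalised mass of the pairs of currents on $\cC$ that form a single cluster, with $y$ as the only source of the first current apart from the ghost, and no source in the second. For $\cC$ disjoint from $A$, put $W^y_A(\cC)=I^y(\cC)\Psi(A\cup\cC)/\Psi(A)$. By switching,
\begin{equation}\label{eq:W}
\sum_\cC W_A^y(\cC)=H_A(y),\qquad\sum_{\cC\ni v}W^y_A(\cC)=G_A(y,v)H_A(v)\lesssim V^{-1/4}G(y,v).
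\end{equation}
Let $D_A$ be the function $D$ for the graph with $A$ removed, extended by zero. By switching, $D_A(x,y)$ is the mass of $\{x\not\lr y\}$ when the first current has sources $xy$. Hence
\begin{equation}\label{eq:D}
D_A(x,y)=\sum_\cC W^y_A(\cC)H_{A\cup\cC}(x)=\sum_{\cC,\cC'}I^y(\cC)I^x(\cC')\frac{\Psi(A\cup\cC\cup\cC')}{\Psi(A)},
\end{equation}
where $A,\cC,\cC'$ are disjoint.

\subsection{Proof of Proposition~\ref{prop:energy}}

We write $\approx$ for equality up to $O(\theta V^{-1/2})$.

\emph{Step 1: moving $x$.} Insert \eqref{eq:H1} into \eqref{eq:D}, with $A=\emptyset$. By \eqref{eq:W}, $\sum_\cC W^y_\emptyset(\cC)|\cC|\lesssim V^{1/4}$. So
\[
D(x,y)\approx\int d\gamma\sum_uK_\gamma(u)\sum_{\cC,\cC'}W^y_\emptyset(\cC)\,W^u_\cC(\cC')\,\rho_\cC(\gamma).
\]
We replace $\rho_\cC$ by $\rho_{\cC\cup\cC'}$. By Lemma~\ref{lem:bb}(c), \eqref{eq:W} and $|K_\gamma|\le r/V$, this costs $O(V^{-1/2}\,r\ell_0\chi/V)$.

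\emph{Step 2: changing the order of exploration.} Put $S=\cC\cup\cC'$. If $\gamma$ avoids $S$, then $\Psi(S)\rho_S(\gamma)$ is the mass of the sourceless pairs of currents off $S$ whose second current avoids $\bar\gamma$. Decompose this mass according to the union $A$ of the clusters of the vertices of $\gamma$. This gives
\[
\Psi(S)\rho_S(\gamma)=\sum_{A\cap S=\emptyset}I_\gamma(A)\Psi(S\cup A),
\]
where the internal mass $I_\gamma(A)$ does not depend on $S$. Let $a(\gamma,A)=I_\gamma(A)\Psi(A)/\Psi(\emptyset)$, so that $\sum_Aa(\gamma,A)=\rho_\emptyset(\gamma)$. By \eqref{eq:D},
\begin{equation}\label{eq:step2}
D(x,y)\approx\int d\gamma\sum_Aa(\gamma,A)\sum_uK_\gamma(u)D_A(y,u).
\end{equation}

\emph{Step 3: fixing the weights.} Let $a^*$ be the weight $a$ for the parameters $(\eps_*,0)$. By Lemmas~\ref{lem:bb}(a) and \ref{lem:cl}(c), $\int\sum_Aa^*|A|\lesssim\ell_0$. We have $I_\gamma\ge I^*_\gamma$. To compare the factors $\Psi(A)/\Psi(\emptyset)$, interpolate as in the proof of \eqref{eq:ratio}. By \eqref{eq:leb} and \eqref{eq:ghs}, their logarithms differ by $O(\eps_*|A|)$. Thus $a\ge a^*(1-O(\eps_*|A|))$. By Lemma~\ref{lem:bb}(c), the total masses of $a$ and $a^*$ differ by $O(\ell_0\eps_*)$. It follows that $\int\sum_A|a-a^*|\lesssim\ell_0\eps_*$. So in \eqref{eq:step2} we may replace $a$ by $a^*$, and then discard the sets with $R|A|>\lambda\Lambda^{1/3}$.

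\emph{Step 4: moving $y$.} Write $D_A(y,u)=\sum_\cC W^u_A(\cC)H_{A\cup\cC}(y)$ and insert \eqref{eq:H2}. By \eqref{eq:W}, $\sum_u|K_\gamma(u)|\sum_{\cC\ni v}W^u_A(\cC)\lesssim rV^{-3/4}$ for every $v$. Hence
\[
\sum_uK_\gamma(u)D_A(y,u)\approx\sum_{u,v}K_\gamma(u)K_{A,y}(v)D_A(v,u).
\]

\emph{Step 5: averaging.} By \eqref{eq:mono}, a pair of clusters that avoids $A$ has a larger weight in $D_A$ than in $D$. Together with \eqref{eq:W}, this gives the lower bound in
\[
-O(V^{-1/2})\sum_{z\in A}\big(G(u,z)+G(v,z)\big)\le D_A(v,u)-D(v,u)\le\sum_{z\in A}G(u,z)G(z,v).
\]
The upper bound follows from the Griffiths inequality and \eqref{eq:simon}. So $\sum_{u,v}|D_A-D|\lesssim|A|V$, and replacing $D_A$ by $D$ costs $O(r^2|A|/V)$. By Assumption~\ref{ass}(ii), the non-zero modes of $D$ contribute $O(\lambda\|K_\gamma\|_2\|K_{A,y}\|_2)=O(\lambda r/V)$. This proves the proposition, with
\[
c_{xy}=\int d\gamma\sum_Aa^*(\gamma,A)\Big(\sum_uK_\gamma(u)\Big)\Big(\sum_vK_{A,y}(v)\Big).\qquad\qed
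\]

\section{Scaling limits}\label{sec:limit}

We return to the two models on $\mathbb T_L$. Put
\[
Y=V^{-3/4}M,\qquad F_L(s,t)=\av{e^{tY}}_{L,\,sV^{-1/2}},
\]
and let $\kappa_j=\kappa_j(s)$ be the cumulants of $Y$. Thus $\kappa_2=V^{-1/2}\chi_L$. The next proposition is proved in Section~\ref{sec:cover}, independently of Sections~\ref{sec:mv} and \ref{sec:energy}.

\begin{proposition}\label{prop:cover}
Let $\tau>0$ be small and $L$ large. Then $\chi_\infty\asymp1/\tau$ and
\[
\max_x|G_{L,\tau}(x)-G_{\infty,\tau}(x)|\lesssim\frac1{\tau V},\qquad0\le\chi_\infty-\chi_L\lesssim\frac{\chi_\infty}{\tau^2V}.
\]
If $\chi_\infty^3h^2$ is at most a small constant, then $0\le m_\infty-m_L\lesssim\chi_\infty h/(\tau^2V)$. If $\tau V^{1/2}$ is large, then $-\kappa_4\gtrsim\kappa_2^4$.
\end{proposition}

\subsection{The heat equation}

\begin{lemma}\label{lem:heat}
Let $s_0=s_0(L)$ be such that $s_0$ and $\kappa_2(s_0)$ are bounded. Then there are $\sa_L=O(1)$ and $c>0$ such that, for $s_0\le s\le(\log L)^5$ and $0\le t\le1$,
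\begin{equation}\label{eq:heat}
\partial_sF_L+\tfrac12\sa_L\big(\partial_t^2F_L-\kappa_2F_L\big)=O\big(e^{-c\sqrt{\log L}}\big).
\end{equation}
For these $s$, the functions $F_L$ and $\partial_sF_L$ are uniformly bounded on compact sets of $t\in\mathbb C$.
\end{lemma}
\begin{proof}
By \eqref{eq:ghs}, $F_L\le e^{\kappa_2t^2/2}$ and $0\le-\partial_s\log F_L\lesssim\kappa_2^2t^2$ for real $t$. Both $F_L$ and $-\partial_sF_L$ have non-negative Taylor coefficients, by the Griffiths inequalities. This proves the last claim.

Let $\tau_0=s_0V^{-1/2}$. By (C1), $\|G_{L,\tau_0}\|_2\lesssim1$. Use Proposition~\ref{prop:cover} for $\tau\ge V^{-1/2}$, and then \eqref{eq:leb} for smaller $\tau$. This gives, for small $\tau\ge\tau_0$,
\[
G_{L,\tau}\le G_c+O\Big(\frac1{(\tau-\tau_0)V+V^{1/2}}\Big),\qquad\chi_L(\tau_0)\gtrsim V^{1/2}.
\]
For the Ising model, Assumption~\ref{ass} now follows from (C1). We take the couplings $J$ at $\tau_0$, with $J'=J/\|J\|_1$, $\Gamma=G_c$ and $\lambda\asymp L^\alpha$.

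For $\varphi^4$ we use the approximation of Simon and Griffiths \cite{SG}. Let $\zeta=(3g)^{-1/4}$. On $\mathbb T_L\times\Z/N\Z$, give distinct sites $(x,i)$ and $(y,j)$ the coupling
\[
N^{-1}\delta(x,y)-\zeta^2N^{-3/2}\big((-\Delta)^{\alpha/2}+\nu\big)(x,y).
\]
As $N\to\infty$ with $L$ fixed, $\varphi_x=\zeta N^{-3/4}\sum_i\sigma_{x,i}$ converges to the $\varphi^4$ field, with all exponential moments and locally uniformly in $\nu$. Let $J'$ be uniform on the other sites of the same block. Up to factors that tend to $1$, the volume, the parameter $\eps$, the field and the off-diagonal two-point function of this Ising model are
\begin{equation}\label{eq:dict}
NV,\qquad\zeta^2N^{-1/2}(\tau-\tau_0),\qquad\zeta N^{-3/4}h,\qquad\zeta^{-2}N^{-1/2}\av{\varphi_x\varphi_y}.
\end{equation}
Its Fourier modes that are not constant on blocks are at most $1$. So Assumption~\ref{ass} holds for all large $N$, with $\Gamma=\delta+O(N^{-1/2})G_c$ and $\lambda\asymp N^{1/2}L^\alpha$.

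In both cases $R$ is independent of $L$ and $N$, and $\Lambda\asymp L^{d/2-\alpha}\to\infty$. In the notation of Section~\ref{sec:energy},
\[
\partial_\eps\log\av{e^{hM}}_{\eps,0}=-\tfrac12\sum_{x,y}J'_{xy}D(x,y),\qquad\bar D=V^{-2}\big(\av{M^2}_{\eps,h}-\av{M^2}_{\eps,0}\big).
\]
So \eqref{eq:heat} is Proposition~\ref{prop:energy} in rescaled variables. For $\varphi^4$, we let $N\to\infty$ along a subsequence on which the constant converges.
\end{proof}

\subsection{Convergence of the amplitudes}

Put $\sfb_L(s)=-\kappa_4/(6\kappa_2^4)$.

\begin{lemma}\label{lem:ampl}
There are $\sa,\sfb\in(0,\infty)$ such that $\chi_\infty(\tau)\sim1/(\sa\tau)$, such that $\sa_L\to\sa$ for every choice of $s_0$ in Lemma~\ref{lem:heat}, and such that $\limsup_L|\sfb_L(s)-\sfb|\lesssim1/s$ for large $s$.
\end{lemma}
\begin{proof}
Take first $s_0=1$. Let $s$ be large, with $s\le(\log L)^5$. By Proposition~\ref{prop:cover} and (C4), $\kappa_2\asymp1/s$ and $|\kappa_4|\lesssim s^{-4}$. By (C5), $0\le\kappa_6\lesssim|\kappa_4|^{3/2}\lesssim s^{-6}$.

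Let $\vartheta=e^{-c\sqrt{\log L}}$. The left side of \eqref{eq:heat} is even and entire in $t$, vanishes at $0$, and is locally bounded. Evaluating it at $\vartheta^{1/6}$ and $2\vartheta^{1/6}$ shows that its coefficients of $t^2$ and $t^4$ are $O(\vartheta^{1/3})$. Up to this error,
\[
\partial_s\kappa_2=-\sa_L\big(\kappa_2^2+\tfrac12\kappa_4\big),\qquad\partial_s\kappa_4=-\sa_L\big(4\kappa_2\kappa_4+\tfrac12\kappa_6\big).
\]
It follows that
\begin{equation}\label{eq:flow}
\partial_s(1/\kappa_2)=\sa_L+O(s^{-2}),\qquad\partial_s\sfb_L=O(s^{-2}).
\end{equation}

By the first equation and Proposition~\ref{prop:cover},
\[
1/(\tau\chi_\infty(\tau))=\sa_L+O(1/s)\qquad\text{for }\tau=sV^{-1/2}.
\]
Take $s=(\log L)^4$, and use the same $\tau$ on a torus of side $L'\in[L,2L]$. We get $|\sa_L-\sa_{L'}|\lesssim(\log L)^{-4}$. This is summable over dyadic scales, so $\sa_L$ has a limit $\sa$, and $1/(\tau\chi_\infty)\to\sa$. The limit is positive because $\chi_\infty\lesssim1/\tau$. The last display holds for any other choice of $s_0$, which therefore gives the same limit.

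By (C5), $\partial_t\log F_L=\kappa_2t+\frac16\kappa_4t^3+O(\kappa_6t^5)$ for all $t\ge0$. Let $u=\chi_\infty^3h^2$ be small. With Proposition~\ref{prop:cover}, the expansion becomes
\[
\frac{m_\infty(\tau,h)}{\chi_\infty h}=1-\sfb_L(s)\,u+O(su^2+s^{-2}).
\]
The left side does not depend on the torus. Take $s=(\log L)^4$ and $u=s^{-3/2}$, and compare $L$ with $L'$ as before. By \eqref{eq:flow}, the values of $\sfb_L((\log L)^5)$ at $L$ and $L'$ differ by $O((\log L)^{-2})$. So they converge to some $\sfb$, and \eqref{eq:flow} gives the stated bound. The last claim of Proposition~\ref{prop:cover} shows that $\sfb>0$.
\end{proof}

\subsection{Identification of the limit}

\begin{proposition}\label{prop:ident}
Let $L\to\infty$ along a sequence on which $s_0(L)\to s_\infty\in\R$ and $\kappa_2(s_0(L))$ is bounded. Then $F_L(\max(s,s_0(L)),t)\to\E[e^{tY_s}]$, locally uniformly in $s\ge s_\infty$ and $t\in\mathbb C$.
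\end{proposition}
\begin{proof}
By Lemma~\ref{lem:heat} the functions form a relatively compact family. Consider a subsequential limit. It consists of the moment generating functions of even laws $\mu_s$. By \eqref{eq:heat} and analyticity,
\[
\partial_s\int f\,d\mu_s=-\tfrac12\sa\operatorname{Cov}_{\mu_s}(y^2,f)
\]
for $f(y)=e^{ty}$, $t\in\mathbb C$. By Fourier inversion, the same holds for smooth $f$ of compact support. Hence $\mu_s\propto e^{-\sa(s-s_\infty)y^2/2}\mu_{s_\infty}$. By (C5) and Hurwitz's theorem, (C6) applies to $\mu_{s_\infty}$.

By Proposition~\ref{prop:cover}, Lemma~\ref{lem:ampl} and (C4), the cumulants of $\mu_s$ satisfy
\[
1/\kappa_2=\sa s+O(1/s),\qquad\kappa_4/\kappa_2^2\to0\qquad(s\to\infty).
\]
The first relation excludes the two-point laws. The second excludes $k\ge1$, because $\kappa_4/\kappa_2^2\to-4k/(2k+1)$. Thus $\mu_s$ has density proportional to $e^{-\sa sy^2/2-U(y)}$, with $U$ of the form \eqref{eq:newman}. Laplace's method gives $1/\kappa_2=\sa s+2u_2+O(1/s)$, so $u_2=0$.

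It remains to remove the sum in \eqref{eq:newman}. Fix $y>0$, and take $\tau=sV^{-1/2}$ and $h=\sa syV^{-3/4}$. Then $\chi_\infty^3h^2\to y^2/(\sa s)$, which is small for large $s$. By Laplace's method,
\begin{equation}\label{eq:laplace}
\lim_L\frac{m_L(\tau,h)}{\chi_\infty h}=1-\frac{U'(y)}{\sa sy}+O(s^{-2}).
\end{equation}
Fix an irrational $\varrho>0$, and choose even $L'$ with $(L'/L)^d\to\varrho$. Along a further subsequence, the tori $\mathbb T_{L'}$, with $s_0=1$, give a potential $\tilde U$ of the form \eqref{eq:newman}. On them the same $(\tau,h)$ corresponds to $(\varrho^{1/2}s,\varrho^{1/4}y)$. By Proposition~\ref{prop:cover}, the left sides of \eqref{eq:laplace} for $L$ and $L'$ differ by $O(s^{-2})$. Comparing the terms of order $1/s$ gives
\[
\frac d{dy}\,\tilde U(\varrho^{1/4}y)=\varrho\,U'(y).
\]
Both sides are meromorphic in $y$. The residues on the left are integers. At a point $ia_j$, the residue on the right would be $\varrho$ times a non-zero integer. So there are no $a_j$, and $U(y)=u_4y^4$. Finally $-\kappa_4/(6\kappa_2^4)\to4u_4$ as $s\to\infty$, and Lemma~\ref{lem:ampl} gives $4u_4=\sfb$.
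\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Fix $s\in\R$ and $R_0>\E[Y_s^2]$. Let $s_0(L)$ be the least $s'\ge s$ with $\kappa_2(s')\le R_0$. It is bounded, by Proposition~\ref{prop:cover}. If $s_0(L)\to s_\infty$ along a subsequence, then Proposition~\ref{prop:ident} gives
\[
\kappa_2(s_0(L))\to\E[Y_{s_\infty}^2]\le\E[Y_s^2]<R_0 .
\]
By continuity of $\kappa_2$, it follows that $s_0(L)=s$ for all large $L$. Hence $F_L(s,t)\to\E[e^{tY_s}]$.

For general $f$, subtract its lattice average. By (C1), the remaining random variable has variance $O(L^\alpha V^{-1/2})\to0$. By the Griffiths inequality, the exponentials in the theorem have second moment at most $F_L(s,2\|f\|_\infty)$, so they are uniformly integrable. The claim about $\chi_\infty$ is in Lemma~\ref{lem:ampl}.
\end{proof}

\section{Plateau}\label{sec:plateau}

We first work under Assumption~\ref{ass}. Put $\Theta=\Gamma*\Gamma*b*(\delta+J)$.

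\begin{proposition}\label{prop:plateau}
Let $1\le S\le r$ and $\ell=V^{1/2}/S$. For every $x\in T$,
\[
\big|G(x)-G_{[\ell]}(x)-\chi/V\big|\lesssim V^{-1/2}\big(S^{-1}+S\,\Theta(x)+\theta\big).
\]
\end{proposition}
\begin{proof}
Integrating over $\ell$-paths from $0$, let $P_0(x)=\int\rho_\EE(\gamma)G_{\EE\sm\bar\gamma}(\gamma^+,x)\,d\gamma$. By \eqref{eq:ratio}, the backbones from $0$ to $x$ without an $\ell$-mark have mass $G_{[\ell]}(x)+O(\ell^{-1}(G_{[\ell]}*G_{[\ell]})(x))$. The paths with $x\in[\gamma]$ contribute $O(G_{[\ell]}(x)/\ell)$ to $P_0(x)$. Therefore
\[
|G-G_{[\ell]}-P_0|\lesssim\ell^{-1}G_{[\ell]}*G_{[\ell]}\lesssim V^{-1/2}(S^{-1}+S\Theta).
\]
The distribution of $\gamma^+$ is at most $R/V+\ell^{-1}\Gamma*J'$. Thin the measure $\rho_\EE(\gamma)d\gamma$ so that this distribution is cut off at $R/V$, and let $P$ be the thinned version of $P_0$. Then
\[
0\le P_0-P\le\ell^{-1}\Gamma*J'*G\lesssim V^{-1/2}(S\Theta+\theta).
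\]
It remains to compare $P$ with $\chi/V$.

Multiplied by $V/R$, the thinned distribution of $(\EE\sm\bar\gamma,\gamma^+)$ is a sink law. By Lemma~\ref{lem:bb}(a) and $\|p_\ell*G\|_\infty\lesssim1/\ell$, its defect is $O(S\,(\delta+J)*G_{[\ell]})$. Let $K=\int\rho_\EE(\gamma)K_\gamma\,d\gamma$, integrated over $\ell_0$-paths from $0$, and put $\mathcal Kf(x)=\sum_uK(u)f(x+u)$. Apply Corollary~\ref{cor:mv}, with $\omega_1=\EE$, to the translates of this sink law. This gives
\[
|P-\mathcal KP|\lesssim V^{-1/2}(\theta+S\Theta).
\]
We have $\|K\|_1\lesssim1$, $\|K\|_\infty\lesssim r/V$ and $\|\Theta\|_1\lesssim\lambda^2$. So the same bound holds for $|P-\mathcal K^2P|$.

The function $|P-G|$ is at most $O(G_{[\ell]})+\ell^{-1}\Gamma*J'*G$. This is $O(V^{-1/2}/S)$ plus a function of mass $O(S\lambda)$. Hence $|\mathcal K^2P-\mathcal K^2G|\lesssim V^{-1/2}(S^{-1}+\theta)$. By Assumption~\ref{ass}(ii),
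\[
\mathcal K^2G=\Big(\sum_uK(u)\Big)^2\frac\chi V+O(\lambda r/V).
\]
Finally $\sum_uK(u)=1+O(\theta)$, by Corollary~\ref{cor:mv} with $\omega=\EE$ and counting measure for $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Let $\tau'>0$ be small, and let $J_\infty$ denote the couplings on $\Z^d$. Proposition~\ref{prop:cover} and \eqref{eq:leb} give
\begin{equation}\label{eq:sub}
|G_{L,\tau'}(x)-G_c(x)|\lesssim\frac1{\tau'V}+\tau'\big(G_c*(\delta+J_\infty)*G_c\big)(x).
\end{equation}
The convolution is bounded and vanishes at infinity, since $G_c\in\ell^2$. By Theorem~\ref{thm:limit} and (C1), $\|G_{L,\tau}\|_2$ is bounded. So \eqref{eq:leb}, together with \eqref{eq:sub} at $\tau'=V^{-1/2}$, proves the uniform bound.

As in the proof of Lemma~\ref{lem:heat}, Assumption~\ref{ass} holds with $s_0=s$. The function $\Gamma*\Gamma$ is bounded and tends to $0$ as $|x|\to\infty$, uniformly in $L$ and $N$. The function $b*(\delta+J)$, summed over blocks in the case of $\varphi^4$, is at most $O(1/V)$ plus the periodisation of a fixed summable function. Hence $\Theta(x)\to0$ uniformly as $|x|\to\infty$.

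Apply Proposition~\ref{prop:plateau}. For $\varphi^4$, use \eqref{eq:dict} and let $N\to\infty$. For large $S$, the function $G_{[\ell]}$ corresponds to some $\tau'\asymp SV^{-1/2}$. By \eqref{eq:sub},
\[
\limsup_{|x|\to\infty}\ \sup_L\big|V^{1/2}(G_{L,\tau}(x)-G_c(x))-\kappa_2(s)\big|\lesssim1/S .
\]
Now let $S\to\infty$, and use $\kappa_2(s)\to\E[Y_s^2]$.
\end{proof}

\section{Comparison with the infinite lattice}\label{sec:cover}

This section proves Proposition~\ref{prop:cover}. For the nearest-neighbour Ising model, zero-field estimates of this kind were obtained in \cite{LPS} by coupling currents. We need long-range interactions and a field, and we use double covers. Partition functions of covers are compared in \cite{Ruo}, and comparisons of Ising correlations under covers are also studied in \cite{Wat}.

\subsection{Double covers}

Consider a finite Ising ferromagnet with couplings $\tilde J$ and field $h$, invariant under an involution $x\mapsto x'$ without fixed points. Its quotient has the same field, and couplings $J_{xy}=\tilde J_{xy}+\tilde J_{xy'}$ between distinct orbits. Tildes refer to the cover, and $G$ is always taken at zero field. Let $\tilde\chi$ and $|\tilde J|$ be the largest row sums of $\tilde G$ and $\tilde J$, and put
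\[
\Xi=\max_x\big(\tilde G(x,x')+(\tilde J\tilde G)(x,x')\big).
\]

\begin{lemma}\label{lem:cover}
We have $|G(x,y)-\tilde G(x,y)|\le\tilde G(x,y')$, and the magnetisations satisfy $m_x\le\tilde m_x$. If $4|\tilde J|\tilde\chi^3h^2\le1$, then $\tilde m_x-m_x\le4\tilde\chi^2\,\Xi\,h$.
\end{lemma}
\begin{proof}
We use the duplicate variables of \cite{Leb}. For one $x$ in each orbit, put $t_x=\frac12(\sigma_x+\sigma_{x'})$ and $q_x=\frac12(\sigma_x-\sigma_{x'})$. Let $S=\{t\ne0\}$. Given $S$, the variables $t$ form an Ising model on $S$ with couplings $2J$ and field $2h$. The variables $q$ form an independent one on $S^c$, with signed couplings $2J^-_{xy}=2(\tilde J_{xy}-\tilde J_{xy'})$.

Two independent copies of the quotient have the same description, with $J$ in place of $J^-$. In that case the law of $S$ satisfies the FKG lattice condition, by the Griffiths inequality. Consider the density of the first law of $S$ with respect to the second. Adding $x$ to $S$ multiplies it by
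\[
e^{2\tilde J_{xx'}}\ \frac{\av{\cosh(2\sum_yJ_{xy}q_y)}_{2J}}{\av{\cosh(2\sum_yJ^-_{xy}q_y)}_{2J^-}},
\]
where the expectations are on $S^c\sm\{x\}$. This is at least $1$, since $|\av{q_A}_{2J^-}|\le\av{q_A}_{2J}$. By FKG, passing to the cover increases $\av{t_x}$ and $\av{t_xt_y}$, and decreases $|\av{q_xq_y}|$. That is,
\begin{equation}\label{eq:tq}
m_x\le\tilde m_x,\qquad\av{\sigma_x\sigma_y}+m_xm_y\le\av{\sigma_x\sigma_y}^\sim+\av{\sigma_x\sigma_{y'}}^\sim,\qquad|\tilde G(x,y)-\tilde G(x,y')|\le G(x,y).
\end{equation}
This proves the first two claims. The argument allows any non-negative invariant field.

For the last claim, treat the ghost as a vertex. Let $\Delta_*$ be the supremum of $\tilde m_x-m_x$ over all $x$ and all invariant sub-environments. Put $\mu=\tilde\chi h$, which bounds all magnetisations. In every invariant sub-environment, \eqref{eq:tq} and \eqref{eq:ghs} give
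\begin{equation}\label{eq:wrap}
\av{\sigma_x\sigma_y}-\av{\sigma_x\sigma_y}^\sim\le\tilde G(x,y')+2\mu\Delta_* .
\end{equation}
Fix such an environment. Expand $\tilde m_x$ in backbones $\tilde\gamma$ from $x$ to the ghost, with orders lifted from the quotient. The backbones that visit both points of some orbit have mass at most $\tilde\chi\,\Xi\,\mu$. The others project injectively to backbones $\gamma$ of the quotient.

By \eqref{eq:mono}, $\tilde\rho(\tilde\gamma)^2$ is at most the ratio of partition functions obtained by removing both lifts of $\bar\gamma$. Remove these points by linear interpolation, in the cover and in the quotient simultaneously. We use \eqref{eq:wrap}, and $m\le\tilde m$ for the ghost edges. This gives
\[
\log\frac{\tilde\rho(\tilde\gamma)}{\rho(\gamma)}\le\big|[\tilde\gamma]\big|\,\big(\Xi+2|\tilde J|\mu\Delta_*\big).
\]
Since $\int\tilde\rho(\tilde\gamma)\,|[\tilde\gamma]|\,d\tilde\gamma\le\tilde\chi\mu$, we conclude that $\Delta_*\le2\tilde\chi\mu\,\Xi+2|\tilde J|\tilde\chi\mu^2\Delta_*$. The last term is at most $\Delta_*/2$.
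\end{proof}

\subsection{Two lower bounds}

The next lemma is a version of estimates of Aizenman and Graham \cite{AG} and of Aizenman and Fern\'andez \cite{AF}; see also \cite{LPS}. We include a proof because we need uniformity in the block size $N$. It does not use Assumption~\ref{ass}.

\begin{lemma}\label{lem:lower}
Assume \eqref{eq:JJ} and $\|G\|_2\le R$. Assume also that $1/\chi$ and $\|(J-RJ')_+\|_1$ are small in terms of $R$. Then, at $\eps=0$,
\[
-\partial_\eps\|G_\eps\|_1\asymp\chi^2,\qquad3\av{M^2}^2-\av{M^4}\gtrsim V\chi^4 .
\]
\end{lemma}
\begin{proof}
Let $W^{zv}(\cC)$ be the $\bM^{zv}_\EE\otimes\bM^\emptyset_\EE$-mass of the event that the cluster of $z$ is $\cC$. Let $G_\cC$ be the two-point function off $\cC$, extended by zero. By switching,
\[
E(x,y):=\tfrac12\av{\sigma_x\sigma_y;M^2}=\sum_{z,w}\bM^{xz}_\EE\otimes\bM^{yw}_\EE[x\not\lr y]=\sum_{z,w,\cC}W^{yw}(\cC)G_\cC(x,z)\le\chi^2,
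\]
and $-\partial_\eps\|G_\eps\|_1=\sum_yJ'_{0y}E(0,y)$.

Write $G(z,v)G(v,w)=\sum_\cC W^{zv}(\cC)G(v,w)$. The terms with $w\in\cC$ sum to $G(z,w)G(v,w)^2$. In the other terms, the Simon--Lieb inequality bounds $G(v,w)$ by $\sum_{x\in\cC}\sum_yG(v,x)J_{xy}G_\cC(y,w)$. Exploring the cluster of $y$ first, we find
\[
\sum_{\cC\ni x}W^{zv}(\cC)G_\cC(y,w)=\sum_{\cC'}W^{yw}(\cC')G_{\cC'}(z,x)G_{\cC'}(x,v).
\]
Bound the last factor by $G(x,v)$ and sum over $z,v,w$. This gives $\chi^2\le\|G\|_2^2\big(\chi+\sum_yJ_{0y}E(0,y)\big)$. Since $E\le\chi^2$, the first claim follows.

For the second claim, put $W=\sum_{z,v}W^{zv}$. Summing the formula for $E$ over $x$ and $y$ gives
\[
3\av{M^2}^2-\av{M^4}=2\sum_\cC W(\cC)\sum_{x,y}\big(G(x,y)-G_\cC(x,y)\big).
\]
Instead of removing $\cC$, lower each coupling by $uJ'_{xy}(\one_\cC(x)+\one_\cC(y))$, where $0\le u\le1/(2R)$. The deficiency is $\dd=u(\delta+J')*\one_\cC$. By \eqref{eq:mono}, $E(x,y)$ decreases by at most the mass of the configurations in which the cluster of $x$ or $y$ contains a removed point. Deleting that point and switching bounds this mass by $2\chi^2((G*\dd)(x)+(G*\dd)(y))$. Put $G'=(\delta+J')*G*(\delta+J')$. Integrating in $u$ and using the first claim, we get
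\[
\sum_{x,y}(G-G_\cC)(x,y)\ge\chi^2\Big(cu|\cC|-2u^2\sum_{x,y\in\cC}G'(x,y)\Big).
\]
By Lemma~\ref{lem:cl}(a), $\sum_\cC W(\cC)|\cC|=V\chi^2$, and
\[
\sum_\cC W(\cC)\sum_{x,y\in\cC}G'(x,y)\le\chi^2\sum_{v,x,y}G(v,x)G(v,y)G'(x,y)\big(G(v,x)+G(v,y)+G(x,y)\big).
\]
The right side is $O(V\chi^2)$, by the Cauchy--Schwarz inequality. Now take $u$ to be a small constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
For $\varphi^4$ we apply both lemmas to the block-spin models and let $N\to\infty$. These models are compatible with quotients of the torus, and they satisfy $\|(J-2J')_+\|_1=O(N^{-1/2})$. By \eqref{eq:dict}, all powers of $N$ cancel.

On a compact interval of small $\tau>0$, Lemma~\ref{lem:lower} applies for large $L$, by (C1) and (C3). It gives $\partial_\tau(1/\chi_L)\asymp1$, with constants independent of the interval. Letting $L\to\infty$, we obtain $\chi_\infty\asymp1/\tau$.

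Double the sides of $\mathbb T_L$ one at a time, in cyclic order. This gives a tower of double covers $T_j$, of volume $2^jV$ and shortest side $L_j\asymp(2^jV)^{1/d}$. By Lemma~\ref{lem:cover} and (C3), the susceptibility and the magnetisation increase along the tower to $\chi_\infty$ and $m_\infty$. For the same reason, the two-point function of $T_j$ is at most the periodisation of $G_{\infty,\tau}$.

Let $|y|_\infty\ge L_j/4$. By (C2), $G_{\infty,\tau}(y)$ is at most the average of $G_{\infty,\tau}$ over the box of radius $L_j/(10d)$ around $y/(4d)$. These boxes are disjoint as $y$ runs over a coset of $L_j\Z^d$. So the two-point function of $T_j$ is $O(\chi_\infty/(2^jV))$ at distances of at least $L_j/4$. At such distances the couplings are $O(L_j^{-d})$. Hence $\Xi\lesssim\chi_\infty/(2^jV)$ on $T_j$.

Summing Lemma~\ref{lem:cover} over $j$ gives the bounds on the two-point function and on the magnetisation. Letting $h\downarrow0$ at each level before summing gives the bound on the susceptibility. Finally, if $\tau V^{1/2}$ is large, then $\chi_L\asymp1/\tau$ and $\|G_{L,\tau}\|_2\lesssim1$. Lemma~\ref{lem:lower} then gives $-\kappa_4\gtrsim\kappa_2^4$.
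\end{proof}

\begin{thebibliography}{99}
\bibitem{A82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86 (1982).
\bibitem{AD} M. Aizenman and H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021).
\bibitem{AF} M. Aizenman and R. Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44 (1986).
\bibitem{AG} M. Aizenman and R. Graham. On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. \emph{Nucl. Phys. B} 225 (1983).
\bibitem{BZ} E. Br\'ezin and J. Zinn-Justin. Finite size effects in phase transitions. \emph{Nucl. Phys. B} 257 (1985).
\bibitem{EN} R. S. Ellis and C. M. Newman. Limit theorems for sums of dependent random variables occurring in statistical mechanics. \emph{Z. Wahrsch. Verw. Gebiete} 44 (1978).
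\bibitem{FFS} R. Fern\'andez, J. Fr\"ohlich and A. D. Sokal. \emph{Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory}. Springer, 1992.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978).
\bibitem{Heg} G. C. Hegerfeldt. Correlation inequalities for Ising ferromagnets with symmetries. \emph{Comm. Math. Phys.} 57 (1977).
\bibitem{Leb} J. L. Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.} 35 (1974).
\bibitem{LPS} Y. Liu, R. Panis and G. Slade. The torus plateau for the high-dimensional Ising model. arXiv:2405.17353.
\bibitem{MMS} A. Messager and S. Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).
\bibitem{MPS} E. Michta, J. Park and G. Slade. Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2306.00896.
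\bibitem{N75} C. M. Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Comm. Math. Phys.} 41 (1975).
\bibitem{N76} C. M. Newman. Fourier transforms with only real zeros. \emph{Proc. Amer. Math. Soc.} 61 (1976). See also the survey by C. M. Newman and W. Wu, arXiv:1901.06596.
\bibitem{Num} E. Nummelin. A splitting technique for Harris recurrent Markov chains. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).
\bibitem{Pan} R. Panis. The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model. arXiv:2406.15243.
\bibitem{P} J. Park. Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$. arXiv:2511.06321.
\bibitem{PS} J. Park and G. Slade. Boundary conditions and the two-point function plateau for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2405.17344.
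\bibitem{Ruo} N. Ruozzi. The Bethe partition function of log-supermodular graphical models. \emph{Adv. Neural Inf. Process. Syst.} 25 (2012).
\bibitem{SG} B. Simon and R. B. Griffiths. The $(\varphi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} 33 (1973).
\bibitem{Wat} Y. Watanabe. A covering conjecture for the first Lee--Yang zero of the ferromagnetic Ising model. arXiv:2612.02542.
\end{thebibliography}

\end{document}
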